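\documentclass{amsart}

\title[Genus one open book decompositions]{Mapping class group relations, transverse surgery, and genus one open book decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm, hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mon}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sg}{\operatorname{sg}}

\newtheorem*{thmA}{Theorem \ref{thm_main}}
\newtheorem*{corA}{Corollary \ref{cor_exact}}
\newtheorem*{thmB}{Theorem \ref{thm_legendrian}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\begin{document}

\begin{abstract}
We show that every contact structure on a closed 3-manifold is supported by an open book decomposition of genus one, and that any given Legendrian link can be placed in a page of such an open book. This settles the support genus problem. In particular Wand's obstruction to planarity, which comes from the signature and Euler characteristic of Stein fillings, determines the support genus exactly whenever it applies, and there is no obstruction in any positive genus. The proof lifts the four-holed torus relation to a cyclic branched cover. This presents an arbitrary contact manifold as surgery on a transverse link which is in good position with respect to two open books at once.
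\end{abstract}

\maketitle

\let\thefootnote\relax\footnotetext{2020 Mathematics Subject Classification. Primary 57K33 \\
Key words and phrases: contact structure, open book decomposition, support genus, mapping class group, transverse surgery, Legendrian link, Stein filling}

\section{Introduction}

By work of Giroux \cite{gi}, every contact structure $\xi$ on a closed 3-manifold is supported by an open book decomposition. The least genus of a page of such an open book is the \emph{support genus} $\sg(\xi)$ of Etnyre and Ozbagci \cite{eo}. Contact structures of support genus zero, called \emph{planar}, are quite special. Etnyre \cite{et1} and Ozsv\'ath, Stipsicz and Szab\'o \cite{oss} gave the first obstructions to planarity. Wand \cite{wand} then combined mapping class group relations with a theorem of Wendl \cite{we} to prove that all Stein fillings of a planar contact manifold have the same sum $e+\sigma$ of Euler characteristic and signature. A relation in the monodromy which changes this sum therefore forces $\sg(\xi)\geq 1$.

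None of these methods separates genus one from higher genus. Whether the support genus can exceed one has been asked since \cite{et1, eo}, and is Problem 3.45 of the list \cite{k3}. Two proposed families of examples were recently eliminated. Orbegozo Rodriguez and Stenhede \cite{ors} showed that connected sums do not increase the support genus. Stenhede \cite{st} found genus one open books for a class of Seifert fibered contact manifolds, including those whose monodromy is a positive power of the twist about a connected boundary.

In this paper we answer the question in general. All 3-manifolds are connected and oriented, and all contact structures are positive and cooriented.

\begin{thmA}
Every contact structure on a closed 3-manifold is supported by an open book decomposition of genus one.
\end{thmA}

The lower bound of \cite{wand} thus becomes an equality. Writing $I(r)$ and $n(r)$ for the signature and total exponent of a relator $r$, we have:

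\begin{corA}
Suppose that $(M,\xi)$ has Stein fillings $X_1,X_2$ with $e(X_1)+\sigma(X_1)\neq e(X_2)+\sigma(X_2)$, or that it is supported by an open book, of any genus, whose positive monodromy admits an allowable relator $r$ with $I(r)+n(r)\neq 0$. Then $\sg(\xi)=1$.
\end{corA}

The construction also has a relative form, which shows that the support genus of a Legendrian knot, as defined by Onaran \cite{on}, is at most one.

\begin{thmB}
Every Legendrian link in a closed contact 3-manifold lies in a single page of a supporting open book of genus one, with page framing equal to contact framing.
\end{thmB}

The proof compares two effects of inadmissible transverse surgery. On a knot lying in a page, surgery with slope $+1$ inserts a left-handed Dehn twist. On a knot meeting each page once, surgery with any integer slope adds a boundary component to the page. Neither changes the genus. We start with an open book of high genus whose monodromy is a product of boundary twists. Away from its binding we construct a second open book, of genus one, whose pages meet many of the curves in the old pages exactly once. Left-handed twists about these curves can then be added to the old monodromy at no cost in the genus of the new open book. A mapping class group relation shows that enough twists are available to reach every contact manifold.

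The second open book is a flat version of the genus one open book on a unit cotangent bundle, which goes back to Birkhoff \cite{bi} and, in the contact setting, to Massot \cite{ma}. Our treatment of the old binding by contact surgery follows Stenhede \cite{st}.

Section \ref{sec_mcg} contains the mapping class group calculation, and Section \ref{sec_surgery} the facts we need about surgery. The two open books are built in Section \ref{sec_two}. We prove Theorem \ref{thm_main} and its corollary in Section \ref{sec_main}, and Theorem \ref{thm_legendrian} in Section \ref{sec_legendrian}. Section \ref{sec_comparisons} relates the results to earlier work.

\section{Mapping class groups and relations}\label{sec_mcg}

We write $\tau_c$ for the right-handed Dehn twist about $c$, and refer to \cite{fm} for standard facts about mapping class groups. We use the following relations.

\begin{lem}[{\cite[Sections 3.2--3.4]{ko}}]\label{lem_torus}
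On a torus with $b$ holes, let $a_1,\dots,a_b$ be disjoint nonseparating curves, in cyclic order, with one hole between each consecutive pair. Let $c$ be a simple closed curve crossing each $a_i$ once. For $b=2,3,4$ respectively, the product of the boundary twists equals
$$(\tau_{a_1}\tau_{a_2}\tau_c)^4,\qquad (\tau_{a_1}\tau_{a_2}\tau_{a_3}\tau_c)^3,\qquad (\tau_{a_1}\tau_{a_3}\tau_c\tau_{a_2}\tau_{a_4}\tau_c)^2.$$
\end{lem}

Let $S^1=\R/2\pi\Z$, and let $T=S^1\times S^1$ have coordinates $(u,v)$. Put
$$p=(0,0),\qquad q=(\pi,\pi),\qquad x_0=(\pi/2,-\pi/2).$$
Fix an odd integer $N\geq 3$. Orient both halves of the diagonal $\{u=v\}$ from $p$ to $q$. Intersection number with their sum defines a homomorphism $h:\pi_1(T\setminus\{p,q\})\to\Z/N$. With a suitable overall sign, it has these values:
\begin{itemize}
\item the circle $\{u=u_0\}$, oriented by $v$, has $h=1$ for $0<u_0<\pi$ and $h=-1$ for $\pi<u_0<2\pi$;
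\item the circles $\{u+v=c\}$ and $\{u-v=c\}$, for $c\neq0$ in $S^1$, have $h=0$;
\item small loops about $p$ and $q$ have $h=\pm2$.
\end{itemize}

Let $\Sigma\to T$ be the associated $N$-fold cyclic branched cover. Since $N$ is odd, $p$ and $q$ have one preimage each, which we denote by the same letters, and $\Sigma$ has genus $N$. We regard $u,v$ as functions on $\Sigma$, and orient $\Sigma^\circ=\Sigma\setminus\{p,q\}$ by $du\wedge dv$. Let $S$ be the compact surface obtained from $\Sigma^\circ$ by adding a boundary circle at each of $p,q$, and let $\tau_p,\tau_q$ be its boundary twists.

The subsets $A_+=\{0<u<\pi\}$ and $A_-=\{\pi<u<2\pi\}$ of $\Sigma^\circ$ are connected annuli. The rest of $\Sigma^\circ$ consists of $N$ open arcs in $\{u=0\}$ and $N$ open arcs in $\{u=\pi\}$, which we call \emph{gates}.

Fix a lift $D\subset A_+$ of the disc of radius $1/10$ about $x_0$, and write $x_0$ for its center as well. Choose marked points $x_1,\dots,x_k$ in the interior of $D$, with distinct values of $u$. Let $\Gamma_k$ be the mapping class group of $S$ fixing $\partial S$ pointwise and fixing each of $x_1,\dots,x_k$. Forgetting the marked points gives a homomorphism $\Gamma_k\to\Gamma_0$.

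\begin{defin}
A \emph{level curve} is a circle $\{u=u_0\}\subset\Sigma^\circ$, with $u_0\neq 0,\pi$, which misses the marked points. A \emph{monotone curve} is a simple closed curve in $\Sigma^\circ\setminus D$ on which $u$ is a diffeomorphism onto $S^1$. We denote by $\M_k\subset\Gamma_k$ the \emph{monoid} generated by
\begin{enumerate}
\item the left-handed twists $\tau_c^{-1}$ about level curves and monotone curves;
\item all elements of $\Gamma_k$ supported in $D$;
\item the right-handed twists $\tau_p$ and $\tau_q$.
\end{enumerate}
\end{defin}

\begin{prop}\label{prop_monoid}
The monoid $\M_k$ contains every element of $\Gamma_k$ whose image in $\Gamma_0$ lies in the subgroup $\langle\tau_p,\tau_q\rangle$.
\end{prop}

\begin{proof}
Let $\U$ be the group of invertible elements of $\M_k$. It contains all classes supported in $D$. If a product of elements of $\M_k$ lies in $\U$, then so does each factor. We show that $\U$ contains $\tau_p$, $\tau_q$ and the kernel of $\Gamma_k\to\Gamma_0$.

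\emph{Step 1: a lifted relation.} Remove from $T$ the image of $D$ and small discs about $p$, $q$ and $-x_0$. Apply the four-holed torus relation to the circles $a_j=\{u=(2j-1)\pi/4\}$ and $c=\{u-v=\pi/2\}$. Put $E=\tau_{a_1}\tau_{a_3}$ and $E'=\tau_{a_2}\tau_{a_4}$, and let
$$c_1=E(c),\qquad c_2=E'(c_1),\qquad c_3=E(c_2),\qquad c_4=E'(c_3).$$
The relation reads $\tau_{c_1}\tau_{c_2}\tau_{c_3}\tau_{c_4}(EE')^2=\tau_\partial$, where $\tau_\partial$ is the product of the boundary twists. As $\tau_\partial$ is central,
$$(\tau_{c_1}\tau_{c_2}\tau_{c_3}\tau_{c_4})^N(EE')^{2N}=\tau_\partial^N.$$

Represent $E,E'$ by maps preserving $u$ and supported near the $a_j$. Since $h(a_1)+h(a_3)=h(a_2)+h(a_4)=0$, each $c_i$ has $h(c_i)=h(c)=0$. Its preimage therefore consists of $N$ monotone curves, and $\tau_{c_i}$ lifts to the product $T_i$ of the twists about them. The preimage of $a_j$ is one level curve $\ell_j$, and $\tau_{a_j}^N$ lifts to $\tau_{\ell_j}$. Likewise the $N$th powers of the boundary twists at $p,q$ lift to $\tau_p,\tau_q$. All these lifts fix the boundary pointwise, so the relation lifts. After the discs other than those at $p,q$ are filled back in, it gives
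\begin{equation}\label{eq_relation}
(T_1T_2T_3T_4)^N(\tau_{\ell_1}\tau_{\ell_2}\tau_{\ell_3}\tau_{\ell_4})^2=\tau_p\tau_q\tau_{\partial D}^N\quad\text{in }\Gamma_k.
\end{equation}
Thus the identity is a product of generators of $\M_k$. It follows that $\U$ contains $\tau_p$, $\tau_q$, each $\tau_{\ell_j}$, and the twist about each lift of each $c_i$.

\emph{Step 2: level curves through $D$.} Let $\ell$ be such a curve, and let $\tilde c$ be a lift of $c_1$. Lemma \ref{lem_torus}, applied to regular neighborhoods of $\ell_1\cup\ell_2\cup\tilde c$ and of $\ell_1\cup\ell\cup\ell_2\cup\tilde c$, gives
$$(\tau_{\ell_1}\tau_{\ell_2}\tau_{\tilde c})^4=\tau_{\partial D}\tau_{\delta},\qquad (\tau_{\ell_1}\tau_\ell\tau_{\ell_2}\tau_{\tilde c})^3=\tau_{\delta_1}\tau_{\delta_2}\tau_{\delta}.$$
Here $\delta$ is the boundary curve common to the two neighborhoods. The curves $\delta_1,\delta_2$ enclose the marked points on the two sides of $\ell$, and can be isotoped into $D$. The first relation shows that $\tau_\delta\in\U$. The inverse of the second then shows that $\tau_\ell\in\U$.

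\emph{Step 3: point pushing.} By the Birman exact sequence, the kernel of $\Gamma_k\to\Gamma_0$ is generated by the maps which push one marked point around a loop missing the others. Fix $i$, and let $\Omega$ be $\Sigma^\circ$ with the marked points other than $x_i$ removed. Let $H\subset\pi_1(\Omega,x_i)$ be the subgroup of loops whose push lies in $\U$. It is invariant under the action of $\U$. We must show that $H=\pi_1(\Omega,x_i)$.

Let $\gamma$ be the loop through $x_i$ on which $u$ is constant. Its push is a quotient of twists about two level curves through $D$, so $\gamma\in H$ by Step 2. Loops in $D$ also lie in $H$. Hence $H$ contains $\pi_1(A_+\cap\Omega,x_i)$.

Let $\tilde c$ be a lift of $c_1$ or $c_2$. It crosses $\gamma$ once. Since $\gamma$ and $\tau_{\tilde c}(\gamma)$ lie in $H$, so does the loop $\tilde c$, joined to $x_i$ by any path in $A_+\cap\Omega$. Applying $\tau_{\ell_3}$ to this loop, we find in the same way that $H$ contains $\ell_3$, joined to $A_+$ along $\tilde c$.

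Now consider the connected covering of $\Omega$ determined by $H$. It contains a homeomorphic lift of $A_+\cap\Omega$ through the base point. From this lift, each gate leads to some component of the preimage of $A_-$. By the previous paragraph, the two gates crossed by $\tilde c$ lead to the same component, and this component covers $A_-$ with degree one. The curves $c_1,c_2$ agree at $u=0$ and $u=\pi$, and their arcs across $0\leq u\leq\pi$ differ by a loop with $h=\pm1$. So the gates can be labeled $G_j\subset\{u=0\}$ and $G'_j\subset\{u=\pi\}$, for $j\in\Z/N$, in such a way that the lifts of $c_1$ join $G_j$ to $G_j'$ and those of $c_2$ join $G_j$ to $G'_{j+1}$. All gates therefore lead to the same component. The covering has degree one, as required.
\end{proof}

\section{Open book decompositions and surgery}\label{sec_surgery}

We write an open book on a closed 3-manifold $M$ as $(B,f)$, with binding $B$ and fibration $f:M\setminus B\to S^1$, or abstractly as $(P,\mon)$, with page $P$ and monodromy $\mon$. A \emph{Giroux form} is a contact form $\alpha$ with $df\wedge d\alpha>0$ on $M\setminus B$ which is positive on $B$, oriented as the boundary of a page. The open book then \emph{supports} $\ker\alpha$. The Reeb field of $\alpha$ is transverse to the pages, so the contact and page framings of a Legendrian knot in a page agree.

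We use the following standard facts \cite{gi, et2}. Every contact structure has a supporting open book. An open book determines the supported contact structure up to isotopy, and positive stabilization does not change it. If the monodromy is a product of right-handed twists, the contact structure is tight.

Call a knot in $M\setminus B$ \emph{horizontal} if it lies in a page. Call an oriented knot a \emph{section} if $f$ maps it to $S^1$ by an orientation preserving diffeomorphism. For the next two lemmas, let $K$ be an oriented link of sections and horizontal knots, and let $L$ be a disjoint link of horizontal knots. A 1-form $\beta$ on $M$ is \emph{adapted} if it is positive on $B\cup K$, vanishes on $TL$, and satisfies $df\wedge d\beta>0$ on $M\setminus B$. The first lemma is the usual argument of Thurston--Winkelnkemper and Giroux, keeping track of $K$ and $L$.

\begin{lem}\label{lem_adapted}
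An adapted form can be made into an adapted Giroux form by adding a form which, outside a small neighborhood of $B$, is a large constant multiple of $df$. The kernels of any two adapted Giroux forms are related by a contactomorphism preserving $K$, $L$ and their framings.
\end{lem}

\begin{proof}
Take coordinates $(s,r,f)$ on a thin tube about $B$ on which $\beta(\partial_s)>0$. Let $\zeta=g(r)\,df$, where $g$ is nondecreasing, equals $r^2$ near $B$, and equals $1$ outside the tube. Then $\beta+C\zeta$ is adapted for $C\geq0$, and
$$(\beta+C\zeta)\wedge d(\beta+C\zeta)=\beta\wedge d\beta+C\,(g\,df\wedge d\beta+g'\beta\wedge dr\wedge df).$$
The coefficient of $C$ is everywhere positive, which proves the first claim. Two adapted Giroux forms $\alpha_0,\alpha_1$ are joined through adapted Giroux forms by the piecewise linear path through $\alpha_0+C\zeta$ and $\alpha_1+C\zeta$, for $C$ large. Now apply Gray stability, followed by the isotopy extension theorem for transverse and Legendrian links \cite{ge}.
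\end{proof}

A transverse knot has a neighborhood with contact structure $\ker(ds+\rho\,d\omega)$, where $(\sqrt\rho,\omega)$ are polar coordinates on the normal disc. To perform \emph{inadmissible surgery} with an integer slope, one replaces the knot by the boundary torus $\rho=0$. One then attaches a layer $T^2\times I$ in which the contact planes continue to rotate, by less than a half turn, until the characteristic foliation has the given slope, and collapses the leaves of that foliation. The result depends only on the transverse knot and the slope; see \cite[Section 2]{co}. For sections, the following lemma is close to \cite[Theorem 1.4]{co}.

\begin{lem}\label{lem_transverse}
Let $\alpha$ be an adapted Giroux form. Perform inadmissible surgery on $K$, with any integer slope on each section, and with slope $+1$ relative to the page framing on each horizontal component. The resulting contact manifold, together with the Legendrian link $L$, is contactomorphic to one with a Giroux form for an open book which agrees with $(B,f)$ outside the surgery tori. In this open book, each section removes a disc from the page, and each horizontal component inserts a left-handed Dehn twist. In particular the genus is unchanged and $L$ remains horizontal.
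\end{lem}

\begin{proof}
We first normalize $\alpha$ near $K$. Near a section, choose coordinates $(\rho,\omega,f)$ such that $d\alpha=d\rho\wedge d\omega$ on each page and $\partial_f$ has the surgery slope. Then $\alpha=df+\rho\,d\omega+dG+H\,df$ for some functions $G,H$. Subtract $d(\chi G)+\chi H\,df$, where $\chi$ is a cutoff function equal to $1$ near the section.

Extend a horizontal component to a family of transverse curves, one in each nearby page. Parametrize each by $s\in S^1$ so that $\alpha(\partial_s)$ is constant along it, and extend $s$ so that it is invariant under the Liouville flow of the pages. Then $\alpha=w\,ds+H\,df$ with $w>0$. The functions $(f,w,s)$ are positively oriented coordinates, and the component is an $s$-circle. Subtract $\chi H\,df$.

These changes do not affect $df\wedge d\alpha$, and give an adapted form. By Lemma \ref{lem_adapted} we may thus assume that $\alpha=C\,df+\rho\,d\omega$ near each section and $\alpha=C\,df+w\,ds$ near each horizontal component, with positive constants $C$.

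At a section, extend $\alpha$ to $-1\leq\rho\leq0$ as $a(\rho)\,df+\rho\,d\omega$. Here $a$ is nondecreasing, equals $1+\rho$ near $-1$, and equals $C$ near $0$. This form is contact because $a-\rho a'>0$. Collapsing the $f$-circles at $\rho=-1$ performs the surgery. The new core is a binding component for $f$, oriented by $-\partial_\omega$, so the form is positive on it. On the pages the differential of the form is $d\rho\wedge d\omega>0$.

At a horizontal component, consider $A=\alpha/w=ds+(C/w)\,df$. This is a connection form, for the circle action $\partial_s$, with positive curvature over a disc in the $(f,w)$-plane. After choosing Darboux coordinates on a smaller disc and changing gauge, we have $A=ds'+\rho\,d\omega$. The orbits give the page framing. So the surgery extends this formula to $\rho\geq-1$ and collapses the direction $\partial_{s'}+\partial_\omega$ at $\rho=-1$.

The circle action on the new solid torus is still free, with connection form $A$, and its quotient is a disc. Identify this with the old disc by a diffeomorphism which is the identity near the boundary. Then $f$ and $w$ become invariant functions on the new solid torus, and $wA$ is a contact form extending $\alpha$. Since $df$ and $dA$ are pulled back from a surface,
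$$df\wedge d(wA)=df\wedge dw\wedge A>0.$$
So $wA$ is a Giroux form. Topologically we have performed $+1$ surgery on a curve in a page, which inserts a left-handed twist.
\end{proof}

Changing the slope on a section by one changes the monodromy by one twist about the new boundary component. We also need the following known result; see \cite{oz} and \cite[Section 3.3]{st}.

\begin{lem}\label{lem_contact}
Let $\alpha$ be a Giroux form for an open book of genus $g$, and let $L$ be a Legendrian link whose components lie in distinct pages. Remove standard neighborhoods of these components and glue in any tight solid tori. The resulting contact manifold is supported by an open book of genus $g$. A Legendrian link which lies in a further page and misses these neighborhoods still lies in a page afterwards.
\end{lem}

\begin{proof}
The new meridians differ from the contact longitudes, by tightness. By \cite{dg, dgs}, the operation is therefore equivalent to contact $(\pm1)$-surgeries on a link obtained from $L$ by repeated Legendrian push-offs and stabilizations. A push-off can be placed in a nearby page. A Legendrian stabilization of either sign can be placed in a page after stabilizing the open book along a boundary-parallel arc \cite{et1, oz}, which preserves the genus. Contact $(\pm1)$-surgery on a knot in a page changes only the monodromy \cite[Theorem 5.7]{et2}. All of this takes place near the binding and the pages containing $L$.
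\end{proof}

\section{Two open book decompositions}\label{sec_two}

On $T\times S^1$ and $\Sigma^\circ\times S^1$, with last coordinate $\theta$, put
$$\lambda=\cos\theta\,du-\sin\theta\,dv,\qquad \alpha_\eps=\lambda+\eps\,d\theta.$$
Then $d\theta\wedge d\lambda=0$ and $\alpha_\eps\wedge d\alpha_\eps=du\wedge dv\wedge d\theta$. Each $\alpha_\eps$ is thus a contact form, with Reeb field $R=\cos\theta\,\partial_u-\sin\theta\,\partial_v$. Near $p$ we use the functions
$$z=u\cos\theta-v\sin\theta,\qquad y=u\sin\theta+v\cos\theta,$$
and near $q$ the same functions of $u-\pi$ and $v-\pi$. In the coordinates $(z,y,\theta)$ we have $\lambda=dz+y\,d\theta$ and $R=\partial_z$. Distances in $T$ and $\Sigma$ refer to the metric $du^2+dv^2$.

We begin with an open book on the 3-torus.

\begin{lem}\label{lem_T3}
For each $0<r_0<1$ there is an open book $(B,f)$ on $T\times S^1$ such that:
\begin{enumerate}
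\item every $\alpha_\eps$ is a Giroux form;
\item the page is a four-holed torus, and each binding component has the form $\{u\pm v=c\}\times\{\theta\}$, with $c\neq0$ and $\theta$ an odd multiple of $\pi/4$;
\item $\{x_0\}\times S^1$ is a section;
\item there is a function $\kappa$ with $f(x,\theta)=u(x)+\kappa(\theta)$ whenever $|\theta|\leq\pi/8$ and $x$ has distance at least $r_0$ from $p$ and $q$;
\item for some $\nu>0$, we have $f=\nu z$ near $\{p\}\times S^1$ and $f=\pi+\nu z$ near $\{q\}\times S^1$.
\end{enumerate}
\end{lem}

\begin{proof}
For a small $\mu>0$ put $(u_0,u_1,u_2,u_3)=(u,\ \mu-v,\ -u,\ \mu+v)$, with indices modulo $4$. On the block where $\theta=j\pi/2+\vartheta$ and $0\leq\vartheta\leq\pi/2$, we have
$$\lambda=\cos\vartheta\,du_j+\sin\vartheta\,du_{j+1},\qquad Ru_j=\cos\vartheta,\qquad Ru_{j+1}=\sin\vartheta.$$
Choose a nondecreasing function $g(\vartheta)$, equal to $0$ on $[0,\pi/8]$ and to $1$ on $[3\pi/8,\pi/2]$, with $g(\pi/4)=1/2$ and $g'(\pi/4)>0$. Let $\kappa:S^1\to\R$ be a small function, to be chosen below. Define a smooth map $F:T\times S^1\to\mathbb{C}$ on each block by
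$$F=e^{i\kappa(\theta)}\big((1-g)e^{iu_j}+g\,e^{iu_{j+1}}\big).$$
Write $\Delta=u_{j+1}-u_j$. The zero set $B$ of $F$ meets each block in the circle $\{\vartheta=\pi/4,\ \Delta=\pi\}$.

A direct calculation gives
\begin{align*}
\operatorname{Im}(\overline F\cdot RF)={}&(1-2g)\big((1-g)\cos\vartheta-g\sin\vartheta\big)\\
&+g(1-g)(\cos\vartheta+\sin\vartheta)(1+\cos\Delta).
\end{align*}
Both terms are nonnegative. The first is positive unless $\vartheta=\pi/4$, and then the second is positive unless $\Delta=\pi$. So $R(\arg F)>0$ off $B$. Along $B$,
$$d(\operatorname{Re}F)\wedge d(\operatorname{Im}F)=g'\,d\theta\wedge d\Delta=\sqrt2\,g'\,d\lambda.$$
Hence $F$ vanishes transversely and $R$ is positively tangent to $B$. Thus $(B,\arg F)$ is an open book satisfying (1) and (4).

On a block, $(u_j,\Delta,\vartheta)$ are coordinates, and $\arg F-u_j$ depends only on $(\Delta,\vartheta)$. An open page therefore meets the block in a copy of the $(\Delta,\vartheta)$-annulus with one point removed. The four pieces are glued cyclically, which gives (2).

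At $x_0$, the values of $\Delta$ on the four blocks are $\mu,\ \pi-\mu,\ \mu,\ \pi-\mu$, and
$$\partial_\theta\arg F=\kappa'+g'\sin\Delta/|F|^2.$$
The last term is nonnegative, has total integral $2\pi$, and is positive on a closed interval about $\theta=\pi/4$. Take $\kappa$ to be a sufficiently small positive multiple of a function whose derivative is positive off the interior of that interval. This gives (3).

It remains to arrange (5). If $\mu$ and $\kappa$ were zero, then $F$ would equal $1$ on $\{p\}\times S^1$. In that case $\arg F$ would have a real lift $G$ over the $r_0$-disc about $p$, with $\partial_zG>0$, such that $G(z,0,\theta)$ has the sign of $z$. So for $\mu$ and $\kappa$ small there are a lift $G$ and small $\nu,b>0$ such that $G-\nu z$ has the sign of $z$ wherever $r_0/4\leq|z|\leq r_0/2$ and $|y|\leq b$.

Let $\chi=\chi_1(z)\chi_2(y)$ be a product of cutoff functions. Here $\chi_1=1$ for $|z|\leq r_0/4$, $\chi_1=0$ for $|z|\geq r_0/2$, and $z\chi_1'\leq0$, while $\chi_2$ equals $1$ near $0$ and is supported in $|y|\leq b$. Replace $G$ by $(1-\chi)G+\chi\nu z$. Its $z$-derivative is
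$$(1-\chi)\,\partial_zG+\chi\nu-(\partial_z\chi)(G-\nu z)>0.$$
Translation by $(\pi,\pi)$ changes the sign of $F$, so the same modification works at $q$. The resulting map $f$ is homotopic to $\arg F$ through fibrations and has all five properties.
\end{proof}

A punctured neighborhood of $p$ or $q$ in $\Sigma$ is part of the cone $\mathcal C$ with polar coordinates $r>0$ and $\psi\in\R/2\pi N\Z$. On $\mathcal C\times S^1$ we have $z+iy=re^{i(\theta+\psi)}$. We fill in the end $r\to0$ in two ways, one suited to $\theta$ and the other to $f$.

\begin{lem}\label{lem_cone}
Let $m\geq0$. The manifold $\mathcal C\times S^1$ can be completed by a circle at $r=0$ to give either of the following open solid tori, each with a contact form equal to $\alpha_1$ on $\{r\geq1\}$.
\begin{enumerate}
\item[(a)] $(U_m,\gamma)$. The core is a binding for $\theta$, and contributes $m$ right-handed boundary twists to the monodromy. The form $\gamma$ is positive on the core. Off the core $d\theta\wedge d\gamma\geq0$, with strict inequality near the core.
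\item[(b)] $(U',\gamma')$. The function $z$ extends smoothly, with $dz\wedge d\gamma'>0$. There is a Legendrian knot in $\{z=0\}$ with a standard neighborhood which is the union of $\{r\leq1\}$ and a collar.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $\psi'=\psi/N\pm m\theta$, and collapse the circles $\psi'=\text{const}$ at $r=0$. The sign is chosen to make the twists right-handed. Choose a nondecreasing function $a(r)$, equal to $r^2$ near $0$ and to $1$ for $r\geq1$. Choose $b(r)$ equal to $r^2-1$ near $0$ and to $0$ for $r\geq2$, with $b'>0$ on $(0,2)$ and $b$ concave on $[1,2]$. Let $\chi(r)$ vanish near $0$ and equal $1$ for $r\geq1$. For small $s>0$ put
$$\gamma=a\,d\theta+b\,d\psi'+s\chi\lambda.$$
On $\{r\leq1\}$ this is a small perturbation of a contact form. On $\{r\geq1\}$,
$$\gamma\wedge d\gamma=b'\,d\theta\wedge dr\wedge d\psi'+s\,(b'\lambda\wedge dr\wedge d\psi'+b\,d\psi'\wedge d\lambda)+s^2\lambda\wedge d\lambda.$$
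Concavity gives $|b|\leq b'$ there. So for small $s$ the first term dominates the second, and $\gamma$ is contact. Moreover
$$d\theta\wedge d\gamma=b'\,d\theta\wedge dr\wedge d\psi'+s\chi'\,d\theta\wedge dr\wedge\lambda$$
is positive for $0<r<2$ and zero for $r\geq2$. On the core $\gamma=-d\psi'$, which is positive for the boundary orientation. For $r\geq2$ we have $\gamma=d\theta+s\lambda$. Taking $sr$ as the new radial coordinate turns this into $\alpha_1$, and we may assume $2s\leq1$.

(b) Put $t=-\psi$ and $\omega=\theta+\psi$. The coordinates $(z,y,t)$ identify $\mathcal C\times S^1$ with the complement of the core in $U'=\R^2\times\R/2\pi N\Z$, and $\omega$ is the polar angle of $(z,y)$. With $w=y+1$ we have $\alpha_1=dz+w(dt+d\omega)$. Choose a nondecreasing function $g(r)$, zero near $0$ and equal to $1$ for $r\geq1$, and put
$$\eta=dt+g(r)\,d\omega,\qquad \gamma'=dz+w\eta.$$
Then $dz\wedge d\gamma'=dz\wedge dw\wedge dt>0$. Also $d\eta=k\,dz\wedge dw$, where $k=g'/r\geq0$.

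Let $G(z,w)=\int_0^zk(z',w)\,dz'$. Then $\eta=dt'+G\,dw$, where $t'-t$ is a function of $(z,w)$. Setting $Z=z+w^2G$ and $t''=t'-wG$, we find
$$\gamma'=dZ+w\,dt''.$$
Since $\partial_zZ\geq1$, the functions $(Z,w,t'')$ are global coordinates on $U'$. So $\gamma'$ is contact, and $U'$ is the 1-jet space of the Legendrian circle $\{Z=w=0\}=\{z=w=0\}$. It is exhausted by standard neighborhoods of this circle, each the preimage of a disc in the $(z,y)$-plane. Take one whose disc contains the unit disc in its interior.
\end{proof}

The dilation $r\mapsto\eps r$ pulls $\alpha_\eps$ back to $\eps\alpha_1$. After rescaling, the lemma therefore applies to $\alpha_\eps$, with the standard neighborhood in (b) lying in a region $r\leq\text{const}\cdot\eps$.

Fix $m,n\geq0$ and $r_0$. Let $(Y,\alpha)$ be the result of completing $(\Sigma^\circ\times S^1,\alpha_\eps)$ using $U_m$ at $p$ and $U_n$ at $q$. Let $(Y',\alpha')$ be the result of using $U'$ at both. Choose a primitive of $du\wedge dv$ on $\Sigma^\circ$. Cut it off to zero near the two cores of $Y$, within the region where $d\theta\wedge d\alpha>0$, to obtain a 1-form $\beta$ on $Y$.

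\begin{prop}\label{prop_two}
For sufficiently small $\eps>0$ the following hold.
\begin{enumerate}
\item The map $\theta$ defines the open book $(S,\tau_p^m\tau_q^n)$ on $Y$, and $\alpha+t\beta$ is a Giroux form for it for all small $t>0$.
\item The lift of the map $f$ of Lemma \ref{lem_T3} extends to an open book of genus one on $Y'$, with Giroux form $\alpha'$.
\item $Y$ and $Y'$ have a common piece $W\subset\Sigma^\circ\times S^1$ on which $\alpha=\alpha'=\alpha_\eps$. Its interior contains all $(x,\theta)$ with $x$ at distance at least $r_0$ from $p$ and $q$. Its complement in $Y'$ consists of standard neighborhoods of Legendrian knots $L_p\subset f^{-1}(0)$ and $L_q\subset f^{-1}(\pi)$. Its complement in $Y$ consists of two tight solid tori.
\end{enumerate}
\end{prop}

\begin{proof}
For small $t$ the form $\alpha+t\beta$ is contact. We have $d\theta\wedge d\alpha\geq0$ off the cores, and $d\theta\wedge d\beta>0$ wherever $\beta$ has not been cut off. Elsewhere $d\theta\wedge d\alpha>0$, and $\beta$ vanishes near the cores. This gives (1). In particular $\ker\alpha$ is tight, by Gray stability and positivity of the monodromy.

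Take $\eps$ so small that the two standard neighborhoods from Lemma \ref{lem_cone}(b) lie in $\{r<r_0\}$ and in the region where Lemma \ref{lem_T3}(5) holds. Let $W$ be the closure of their complement. The functions $\nu z$ and $\pi+\nu z$ extend $f$ over these neighborhoods, with $df\wedge d\alpha'>0$. This proves (3), and all of (2) except the value of the genus.

For small $\eps$ the page $f^{-1}(\pi/2)$ lies in $W$. It is thus an unbranched $N$-fold cover of a four-holed torus, and has Euler characteristic $-4N$. By Lemma \ref{lem_T3}(2), $h$ vanishes on each binding component in $T\times S^1$, so the page has $4N$ boundary components. It is connected, being a page of an open book on a connected manifold. Its genus is therefore one.
\end{proof}

\section{The support genus}\label{sec_main}

Let $P_k$ be the surface obtained from $S$ by removing small open discs $D_1,\dots,D_k\subset D$ about the marked points. Capping with marked discs sends a mapping class $\mon$ of $P_k$ to an element $\widehat\mon\in\Gamma_k$, which determines $\mon$ up to twists about the $\partial D_i$.

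\begin{lem}\label{lem_stabilize}
Every closed contact 3-manifold is supported by an open book $(P_k,\mon)$ with $\widehat\mon\in\M_k$, for some odd $N\geq3$ and some $k\geq1$.
\end{lem}

\begin{proof}
Stabilize a supporting open book until it has odd genus $N\geq3$ and at least three boundary components. It then has the form $(P_k,\mon)$ with $k\geq1$. Let $\mon_0$ be the image of $\mon$ in $\Gamma_0$.

The group $\Gamma_0$ is generated by twists about nonseparating curves, all of which are conjugate. The chain relation writes the central element $\tau_p\tau_q$ as a product of such twists. So, modulo $\tau_p\tau_q$, the inverse of each generator is a positive word in the generators. Hence there is a product $\omega$ of right-handed nonseparating twists with $\omega\mon_0\in\langle\tau_p,\tau_q\rangle$.

Any curve $c$ in this product can be isotoped in $S$ to cross $D_1$ in one arc and to miss the other $D_i$. Stabilize along the arc $c\cap P_k$, taking as 1-handle a neighborhood of $c\cap D_1$. This splits $D_1$ into two discs and multiplies $\mon_0$ by $\tau_c$. Doing so for each twist of $\omega$, we reach an open book to which Proposition \ref{prop_monoid} applies.
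\end{proof}

\begin{thm}\label{thm_main}
Every contact structure on a closed 3-manifold is supported by an open book decomposition of genus one.
\end{thm}

\begin{proof}
Let $(P_k,\mon)$ support $(M,\xi)$, as in Lemma \ref{lem_stabilize}. Write
$$\widehat\mon=\tau_p^m\tau_q^n\,g_1\cdots g_l,\qquad m,n\geq0,$$
where each $g_j$ is either supported in $D$ or is a left-handed twist about a level or monotone curve. Choose $r_0<1$ less than the distance from $p$ and $q$ to $D$ and to all these curves. Take $Y$, $Y'$, $W$ and $\eps$ from Proposition \ref{prop_two}.

We encode the word as a link $K\subset W$. Begin with the $k$ \emph{strands} $\{x_i\}\times S^1$. Assign to the $g_j$ disjoint intervals of heights in $(0,\theta_0)$, in the order in which they act, where $\theta_0<\pi/8$. If $g_j$ is supported in $D$, let the strands perform the corresponding pure braid in $D$ over its interval. If $g_j=\tau_c^{-1}$, add a component $c\times\{\theta_j\}$ with $\theta_j$ in its interval.

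Orient the monotone curves by $du$ and the level curves by $-dv$. On these components $\alpha_\eps=\cos\theta_j\,du-\sin\theta_j\,dv$, which is positive when $\theta_0$ is small. Next shrink the strands towards $\{x_0\}\times S^1$ by a dilation of $D$, and move the level curves which meet $D$ towards $u=\pi/2$ by the same factor. This does not change the monodromy which $K$ encodes. The strands converge in $C^1$ to $\{x_0\}\times S^1$, on which both $\alpha_\eps=\eps\,d\theta$ and $df$ are positive.

We may thus assume that $K$ is a transverse link. By Lemma \ref{lem_T3}(3) and (4), its components are positioned as follows.
\begin{center}
\begin{tabular}{l|l|l}
component & for $\theta$ on $Y$ & for $f$ on $Y'$\\ \hline
strand & section & section\\
monotone curve & horizontal & section\\
level curve & horizontal & horizontal
\end{tabular}
\end{center}
Along a level curve the pages of $\theta$ and $f$ meet transversely, so they induce the same framing.

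Let $Y_K$ and $Y'_K$ be the results of the same inadmissible surgery on $K$ in $Y$ and in $Y'$. On the monotone and level curves we use slope $+1$ relative to the pages of $\theta$. On the strands we use integer slopes, chosen below.

For small $t\geq0$ the link $K$ is transverse to $\ker(\alpha+t\beta)$. By Gray stability we may therefore compute $Y_K$ using a Giroux form for $\theta$. Lemma \ref{lem_transverse} shows that $Y_K$ is supported by an open book with page $P_k$ whose monodromy has image $\widehat\mon$ in $\Gamma_k$. Choose the slopes on the strands so that this monodromy is exactly $\mon$. Then $Y_K$ is contactomorphic to $(M,\xi)$.

Lemma \ref{lem_transverse} also applies to $f$, with $L=L_p\cup L_q$. It shows that $Y'_K$ is supported by an open book of genus one, with the Legendrian knots $L_p,L_q$ in distinct pages. By Proposition \ref{prop_two}(3), $Y_K$ is obtained from $Y'_K$ by replacing standard neighborhoods of these knots with tight solid tori. Lemma \ref{lem_contact} completes the proof.
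\end{proof}

We recall the terminology of \cite{wand}. A monodromy is \emph{positive} if it is a product of right-handed twists. It \emph{admits} the relator $r=\lambda_1^{-1}\lambda_2$, where the $\lambda_i$ are positive words representing the same mapping class, if $\lambda_1$ occurs in one of its positive factorizations. The relator is \emph{allowable} if all its curves are homologically nontrivial. Its total exponent is $n(r)$, and $I(r)$ is its signature in the sense of Endo and Nagami \cite{en}.

\begin{cor}\label{cor_exact}
Suppose that $(M,\xi)$ has Stein fillings $X_1,X_2$ with $e(X_1)+\sigma(X_1)\neq e(X_2)+\sigma(X_2)$, or that it is supported by an open book, of any genus, whose positive monodromy admits an allowable relator $r$ with $I(r)+n(r)\neq 0$. Then $\sg(\xi)=1$.
\end{cor}

\begin{proof}
Wand \cite{wand} proves that either hypothesis implies that $\xi$ is not planar. Theorem \ref{thm_main} gives the upper bound.
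\end{proof}

\section{Legendrian links}\label{sec_legendrian}

A small perturbation of the contact form makes certain level curves Legendrian. Since these are horizontal for both open books, they can be used to carry a Legendrian link through the construction.

\begin{thm}\label{thm_legendrian}
Every Legendrian link in a closed contact 3-manifold lies in a single page of a supporting open book of genus one, with page framing equal to contact framing.
\end{thm}

\begin{proof}
\emph{Step 1: the monodromy.} The link $\Lambda=\Lambda_1\cup\dots\cup\Lambda_d$ lies in a page of some supporting open book \cite[Section 4]{et2}. After stabilizing, we may assume that each component is nonseparating and that the page is some $P_k$ with $k\geq1$. Push the components into distinct pages. Identify each of these pages with $P_k$ so that its component becomes the level curve $\ell=\{u=3\pi/2\}$. This writes the monodromy as a product of maps $\mon_1,\dots,\mon_d$, each from one of these pages to the next. By Lemma \ref{lem_adapted}, these maps determine $(M,\xi,\Lambda)$.

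The stabilizations in Lemma \ref{lem_stabilize} can be performed between any two consecutive pages without affecting $\Lambda$. So we may assume that every $\widehat\mon_j$ lies in $\M_k$. Write each as a word in the generators. By inserting the relation \eqref{eq_relation}, we may assume that each word involves a monotone curve. By a small isotopy, we may assume that none of the level curves in the words is $\ell$.

\emph{Step 2: the contact forms.} Construct $Y$ and $Y'$ for the product of these words as before. The cores of $A_+$ and $A_-$ are independent in $H_1(\Sigma^\circ;\R)$. We can therefore choose $\beta$ to equal $(u-3\pi/2)\,dv$, with $0<u<2\pi$, on compact subannuli of $A_\pm$ whose interiors contain $D$, $\ell$ and all level curves in the words. Let $\chi$ be a cutoff function supported in the interior of $W\cap\{|\theta|\leq\pi/8\}$, and equal to $1$ near all points $(x,0)$ with $x$ at distance at least $r_0$ from $p$ and $q$. Fix $t>0$ so small that:
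\begin{itemize}
\item $\alpha+t\beta$ is a Giroux form for $\theta$, and $\alpha'+t\chi\beta$ is a Giroux form for $f$;
\item all convex combinations of $\alpha+t\beta$ and $\alpha+t\chi\beta$ are contact, and are positive on $\{x_0\}\times S^1$ and on the monotone curves at height $0$.
\end{itemize}
We use the forms $\alpha+t\chi\beta$ on $Y$ and $\alpha'+t\chi\beta$ on $Y'$. They agree on $W$ and are unchanged outside it.

On a level curve in one of the subannuli, at small height $\theta$, all these forms restrict to
$$\big(t(u-3\pi/2)-\sin\theta\big)\,dv.$$
Now choose $\theta_0$ small compared with $t$, and construct $K$ as before. Its level components are transverse when suitably oriented. At heights $\theta'_j$ separating the $d$ words, place the curves
$$\Lambda'_j=\{u=3\pi/2+t^{-1}\sin\theta'_j\}\times\{\theta'_j\}.$$
These are Legendrian for all the forms above, are disjoint from $K$, and are horizontal for both $\theta$ and $f$. Let $\Lambda'$ be their union. Gray stability and Lemma \ref{lem_transverse} show that $(Y_K,\Lambda')$ is contactomorphic to $(M,\Lambda)$. They also show that $\Lambda'\cup L_p\cup L_q$ is horizontal and Legendrian for a Giroux form $\alpha''$ of the genus one open book on $Y'_K$.

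\emph{Step 3: moving into one page.} The values $f(\Lambda'_j)$ lie in a short interval $J$ near $3\pi/2$. The annuli $\{\theta=\theta'_j,\ f\in J\}$ are disjoint and miss $K$. They meet each page over $J$ in $d$ curves. In the torus obtained by capping off the page these curves are parallel, and they are essential because they cover essential curves in the capped page of Lemma \ref{lem_T3}. The region between two consecutive curves contains a boundary component coming from a monotone curve. The remaining region contains the binding of $Y'$.

Every complementary region of the $d$ curves thus meets the boundary of the page. This is the condition for Legendrian realization: each page over $J$ has a primitive of an area form which vanishes on these curves and agrees with $\alpha''$ near the boundary. Choose such primitives locally smoothly in $f$, and patch them to $\alpha''$ by a partition of unity in $f$. We get an adapted form which vanishes on all the horizontal circles of the $d$ annuli. By Lemma \ref{lem_adapted} we may replace $\alpha''$ by a Giroux form with the same property. Sliding along the annuli is now a Legendrian isotopy, disjoint from $L_p\cup L_q$, which takes $\Lambda'$ into one page. Lemma \ref{lem_contact} completes the proof.
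\end{proof}

\section{Comparisons with existing results}\label{sec_comparisons}

The closest earlier result is the following.

\begin{thm}[Stenhede {\cite[Theorem A]{st}}]
Let $M$ be Seifert fibered over a closed oriented surface of positive genus, with at most one exceptional fiber. Every contact structure on $M$ with maximal twisting number $-1$ has support genus at most one.
\end{thm}

The proof in \cite{st} identifies such a manifold, outside a tight solid torus, with the complement of a Legendrian fiber in a unit cotangent bundle. It then applies Lemma \ref{lem_contact} to Massot's open book. This corresponds to the case of our argument in which $K$ is empty. The passage to arbitrary contact manifolds rests on the observation that monotone curves are horizontal for one open book and sections for the other, together with Proposition \ref{prop_monoid}.

By Theorem \ref{thm_main}, the obstructions of \cite{et1} and \cite{oss} also determine the support genus whenever they apply. So does any characterization of planarity. For example, Ghiggini, Golla and Plamenevskaya \cite{ggp} show that the canonical contact structure on the link of a normal surface singularity is planar exactly when the singularity is rational with reduced fundamental cycle. For every other normal surface singularity the support genus is therefore one.

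Wand \cite{wand} observed that his method, which depends on Wendl's theorem, gives no obstruction beyond genus zero. Theorem \ref{thm_main} shows that no other method can do so: a restriction on the fillings of all contact manifolds with genus one open books holds for all contact manifolds. In the same way, the existence of contact manifolds with genus one open books and arbitrarily large Stein fillings \cite[Corollary D]{st} now follows from any of the examples of \cite{bvhm}.

Finally, our construction concerns only the contact boundary. It adds many binding components, and it does not show that a given Stein filling carries a Lefschetz fibration of genus one. Indeed, Brejevs and Wand \cite{bw} have shown that a genus one open book of a Stein fillable contact manifold need not have positive monodromy.

\end{document}
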